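# Exponential mixing for an open and dense set of partially hyperbolic surface maps, and for Viana maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an open and dense set of smooth partially hyperbolic surface endomorphisms has finitely many physical measures, which attract almost every point and are exponentially mixing up to a period. Critical points are allowed, and nothing is assumed about the central Lyapunov exponent. We also prove that Viana maps have exponential decay of correlations for Hölder observables. The main tool is a Banach space that measures oscillation on jets of unstable curves, which we control by decoupling for the moment curve.

## 1. Introduction

Giulietti, Marmi and Tanzi [GMT] study skew products $F(t,x)=(g(t),f(t,x))$, in which an expanding map $g$ forces arbitrary fibre dynamics. They prove exponential decay of correlations up to an additive error, which is small when $g$ is very expanding. They point out that their hypotheses provide neither physical measures nor exact decay. We obtain both for an open and dense set of systems with one-dimensional base and fibre. Neither large expansion nor a skew-product structure is needed.

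Let $M$ be a compact smooth surface, possibly with boundary. A map $F:M\to\operatorname{int}M$ is *partially hyperbolic* if there are a continuous line field $E^c$ with $DF(E^c)\subset E^c$ and a continuous Riemannian metric such that
$$\lambda_u>\max(1,\lambda_c).$$
Here $\lambda_c$ and $\lambda_u$ are the norms of $DF$ on $E^c$ and on $TM/E^c$. This is the definition of [T1], written in an adapted metric. The condition is $C^1$-open, and $E^c$ depends continuously on $F$. Critical points, where $\lambda_c=0$, are allowed. We write $\lambda_{c,n},\lambda_{u,n}$ for the corresponding factors of $F^n$.

**Definition.** $F$ has property **(EM)** if there are $p\ge1$ and probability measures $\mu_1,\dots,\mu_N$, permuted by $F$ and fixed by $F^p$, with the following properties.

1. The basins $B_i=\{z:\frac1n\sum_{j<n}\delta_{F^{pj}z}\to\mu_i\}$ have positive area and cover almost all of $M$.
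2. For every $\alpha\in(0,1]$ there are $C,c>0$ such that, for all $\phi,\psi$ of $\alpha$-Hölder norm at most one,
$$\Big|\int\psi\cdot\phi\circ F^{pn}\,d\mu_i-\mu_i(\psi)\mu_i(\phi)\Big|\le Ce^{-cn},$$
$$\Big|\int\psi\cdot\phi\circ F^{pn}\,d\mathrm{Leb}-\sum_i\mu_i(\phi)\int_{B_i}\psi\,d\mathrm{Leb}\Big|\le Ce^{-cn}.$$

The physical measures of $F$ are then the averages of the $\mu_i$ over cycles.

### Previous results

Tsujii [T1] proved that finitely many physical measures attract almost every point for a *residual* set of partially hyperbolic $C^r$ surface maps, $r\ge19$. His theorem gives no mixing rate. He suggested that its conclusion should hold on an open and dense set.

Rates of mixing are known under sign conditions on the central exponent; see for example [D, G]. Without such conditions, exponential mixing was proved for local diffeomorphisms satisfying pinching and transversality by Castorrini and Liverani [CL], and for virtually expanding local diffeomorphisms by Tsujii [T2]; see also [CF]. Tsujii and Zhang [TZ] treat diffeomorphisms near time-one maps of generic volume-preserving three-dimensional Anosov flows.

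The basic example with critical points is the Viana map [V]. The best known bound for the correlations of its absolutely continuous invariant measure is Gouëzel's $O(e^{-c\sqrt n})$ [G]. Exponential mixing was recently proved for its measure of maximal entropy [DL].

### New results

**Theorem A.** Property (EM) holds on an open and dense subset of the partially hyperbolic maps in $C^\infty(M,M)$. The same is true among the skew products $(g(t),f(t,x))$ with $|\partial_xf|<|g'|$ over any fixed smooth circle map with $|g'|>1$.

**Theorem B.** Let $d\ge16$ be an integer, $a\in\mathbb R$ and $\alpha\neq0$. Suppose that
$$F(t,x)=(dt,\ a+\alpha\sin2\pi t-x^2)$$
maps $\mathbb T\times I_0$ into its interior, where $I_0\subset(-2,2)$ is a compact interval. Then every map sufficiently $C^3$-close to $F$ has (EM). In particular, every mixing absolutely continuous invariant probability of such a map has exponential decay of correlations for Hölder observables.

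Thus $e^{-c\sqrt n}$ improves to $e^{-cn}$ for Viana maps. We do not need $a$ to be a Misiurewicz parameter or $\alpha$ to be small.

The next theorem removes the error term of [GMT] for a large class of their additive models.

**Theorem C.** Let $T,h\in C^3(\mathbb T,\mathbb T)$. Suppose that all critical points of $T$ are nondegenerate, that $h$ is onto, and that every level set of $h'$ has measure zero. Then for all large $d$, the map $(dt,\ T(x)+h(t))$ has (EM) with $N=p=1$.

Some condition on $h'$ is necessary, since $(dt,x+t)$ preserves the function $(d-1)x-t$.

All three theorems follow from one criterion, which has two hypotheses. The first is:

**(N)** Zero is a regular value of $\det DF$, and every critical point is a fold or a cusp.

In local coordinates where $F(s,x)=(s,f(s,x))$, the second part says that $\partial_xf,\partial_x^2f,\partial_x^3f$ have no common zero. Condition (N) is $C^3$-open. By Thom transversality it is $C^\infty$-dense, also among skew products. By Rolle's theorem it gives a bound $D$ on the number of preimages of a point, uniform near $F$.

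For the second hypothesis, note that $F$ induces a map $\hat F$ on $k$-jets of unparametrized curves transverse to $E^c$. Each backward orbit determines an unstable curve through its endpoint. Let $\mathcal J_k$ be the compact set of $k$-jets of these curves.

**(T$_k$)** There are $\tau_0>0$ and $n_0\ge1$ such that, for every $\mathbf j\in\mathcal J_k$,
$$\sum_{\mathbf i\in\mathcal J_k:\ \hat F^{n_0}\mathbf i=\mathbf j}\frac{\lambda_{c,n_0}(\mathbf i)^{\tau_0}}{\lambda_{u,n_0}(\mathbf i)}<1 .$$

The factors are evaluated at the base point of $\mathbf i$.

**Theorem D.** Let $k\ge1$, and let $F$ be a partially hyperbolic $C^{2k+1}$ map satisfying (N) and (T$_k$). Then every map sufficiently $C^{2k+1}$-close to $F$ has (EM).

Condition (T$_k$) descends from Tsujii's transversality condition, with two differences. The central derivative is in the numerator, so critical points do no harm. Jets of any order are allowed, which makes density easy to prove.

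The use of averages along unstable curves follows [D], and the treatment of short curves follows [DeL]. Decoupling has been applied to families of polynomial curves in projection theory; see [GGW].

Our results concern surfaces only, and both observables must be Hölder.

## 2. Admissible graphs

Through Section 6, $F$ satisfies the hypotheses of Theorem D and $r=2k+1$.

Write $F=(F_1,F_2)$ in local coordinates $(t,x)$. Along a graph $x=\gamma(t)$, put
$$u=\tfrac{d}{dt}F_1(t,\gamma(t)),\qquad v=\det DF/u .$$
If $u\ne0$, the image is locally a graph $\tilde\gamma$. For $i\ge2$ the chain rule gives
$$\tilde\gamma^{(i)}=u^{-i}\Big(v\gamma^{(i)}+(-\tilde\gamma',1)\cdot D^iF[(1,\gamma'),\dots,(1,\gamma')]\Big)+E_i.\tag{1}$$
Here $E_i$ is a sum of products of at least two derivatives of $\gamma$ or $F$, of orders $j_l\ge2$ with $\sum(j_l-1)=i-1$. The coefficients depend only on first derivatives.

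In orthonormal frames whose second vector spans $E^c$, the map $DF$ acts on slopes affinely, with ratio $\pm\lambda_c/\lambda_u$. Fix $b>1$ with $b^2\lambda_c<\lambda_u$. Choose successively:

- a large constant $R_1$;
- finitely many small charts whose coordinate frames are close to such frames;
- large constants $R_2,\dots,R_r$.

Each chart has a closed *outer square* and a smaller concentric *inner square*. The interiors of the inner squares cover $F(M)$.

A graph is *admissible* if it lies in an outer square and $\|\gamma^{(i)}\|_{L^\infty}\le bR_i$ for $1\le i\le r$. It is *strict* if it lies in an inner square and satisfies these bounds with $R_i$ in place of $bR_i$.

By (1), the choices can be made so that the following hold for $F$ and all nearby maps.

- On admissible graphs, $|u|\ge\lambda>1$ and $|v/u|\le b^{-2}$.
- There is $\ell_0>0$ such that, if $\gamma$ is admissible, $n\ge1$, and $F^n\gamma$ has length at most $\ell_0$, then $F^n\gamma$ is a strict graph in some chart.

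Let $u_n,v_n$ be the factors $u,v$ for $F^n$. Admissible directions are uniformly transverse to $E^c$, so
$$|u_n|\asymp\lambda_{u,n},\qquad |v_n|\asymp\lambda_{c,n}\tag{2}$$
with constants independent of $n$. If $F^n\gamma$ has length at most $\ell_0$, the usual distortion estimate shows that $\log|u_n|$ has uniformly bounded variation on $\gamma$.

Let $\mathcal A$ be the compact set of admissible $k$-jets. Then $\hat F\mathcal A\subset\mathcal A$, and the graph transform gives $\mathcal J_k=\bigcap_m\hat F^m\mathcal A$. Put
$$\Theta_n=\sup_{\mathbf j}\sum_{\mathbf i\in\mathcal A:\ \hat F^n\mathbf i=\mathbf j}\lambda_{c,n}(\mathbf i)^{\tau_0}/\lambda_{u,n}(\mathbf i).$$
Critical points have weight zero, and $\hat F$ is injective on the jets at a regular point. Each sum therefore has at most $D^n$ nonzero terms.

**Lemma 1.** For $F$ and all nearby maps, $\Theta_n$ decays exponentially.

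*Proof.* We claim that there are $m$ and $\vartheta<1$ such that, for all $G$ near $F$, the sums in (T$_k$) taken over $\hat G^m\mathcal A$ are at most $\vartheta$.

Otherwise there are $G_m\to F$ and $\mathbf j_m$ whose sums are at least $1-1/m$. Pass to a subsequence along which the jets of nonzero weight converge. Their limits lie in $\mathcal J_k$ and have a common image. The weights of those converging to critical points of $F^{n_0}$ tend to zero. The others have distinct limits, because $G_m^{n_0}$ is injective on a fixed neighbourhood of each regular point. This contradicts (T$_k$).

Since $\hat G^m\mathcal A$ is forward invariant, the claim gives $\Theta_n\le C\vartheta^{n/n_0}$. ∎

The rest of the proof uses only (N) and Lemma 1, so it suffices to treat $F$ itself.

## 3. The norms

Put $\Lambda=\max\lambda_u$, and fix $\epsilon>0$ with $\Theta_n\Lambda^{3\epsilon n}\to0$. Set
$$\theta=2/r,\qquad \tau=\tau_0+2\epsilon,\qquad q=\max\{r^2,\,6(r+\tau)\}.$$
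Note that $\theta\le2/3$ and $k\theta<1$. Let $\delta_0>0$ be small in terms of the charts, $b$ and the $R_i$.

Abbreviate $\int_J\phi(t,\gamma(t))\,dt$ to $\int_J\phi(\gamma)$. For Lipschitz $\phi$, define
$$|\phi|_0=\sup\Big|\int_I\phi(\gamma)\Big|,\qquad |\phi|_1=\sup|I|^{-5/6}\Big|\int_I\phi(\gamma)\Big|,$$
where the suprema are over admissible graphs $\gamma$ with domain $I$. With $\|a\|_{BV}=\sup|a|+\operatorname{Var}a$, integration by parts gives
$$\Big|\int_Ja\,\phi(\gamma)\Big|\le\|a\|_{BV}\sup_{J'\subset J}\Big|\int_{J'}\phi(\gamma)\Big|.\tag{3}$$
Throughout, $J$ and $J'$ denote intervals.

Let $U\phi=\phi\circ F$. If $F^n\gamma$ is longer than $\ell_0$, cut it into pieces of length between $\ell_0/2$ and $\ell_0$. Otherwise it is a single graph, over an interval of length at least $\lambda^n|I|$. Bounded distortion and (3) give
$$|U^n\phi|_0\le C|\phi|_0,\qquad |U^n\phi|_1\le C\lambda^{-n/6}|\phi|_1+C|\phi|_0.\tag{4}$$

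**Cells.** Let $\rho^r\le\delta\le\delta_0$. A *$(\delta,\rho)$-cell* is specified by a chart, an integer $m$, and a unit lattice cube in $\mathbb R^r$. It consists of the pairs $(t_0,P)$ with
$$t_0\in[m\rho,(m+1)\rho),\qquad P(t)=\delta\sum_{i<r}c_i\Big(\frac{t-m\rho}{\rho}\Big)^i,$$
where $(c_i)$ lies in the cube. A graph belongs to the cell containing its left endpoint and its Taylor polynomial of degree $r-1$ there. At most $C\rho^{-1}\delta^{-r}$ cells contain admissible graphs.

Taylor's theorem and the equivalence of norms on polynomials give the following fact.

**(P)** An admissible graph over an interval of length $O(\rho)$ differs from its Taylor polynomial by $O(\delta\rho^{-i})$ in the $i$-th derivative. If two such graphs are $O(\delta)$-close on an interval of length $\asymp\rho$, their $i$-th derivatives are $O(\delta\rho^{-i})$-close there. The graphs that are $O(\delta)$-close to a given function on a given interval of length $\asymp\rho$ occupy $O(1)$ cells.

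**Strips.** A *$(\delta,\rho)$-strip* $S$ is a pair of admissible graphs $\gamma,\bar\gamma$ over one interval $I$ of length $\rho$, with $|\gamma-\bar\gamma|\le\delta$. It belongs to the cell of $\gamma$. Define
$$|S|_\phi=\frac1\rho\sup_{J\subset I}\Big|\int_J\big(\phi(\gamma)-\phi(\bar\gamma)\big)\Big|,\qquad V(\phi;\delta,\rho)=\rho\sum_{\text{cells }Q}\ \sup_{S\in Q}|S|_\phi^q .$$
Define $V^\circ$ in the same way using only strict graphs. Both $V^{1/q}$ and $(V^\circ)^{1/q}$ are seminorms. Finally, put
$$[\phi]=\sup_{\delta\le\delta_0}\big(\delta^{-\tau}V(\phi;\delta,\delta^\theta)\big)^{1/q},\qquad \|\phi\|=[\phi]+|\phi|_1 .$$
The count of cells shows that $\|\phi\|\le C\|\phi\|_{\rm Lip}$.

**Negligible errors.** An error $O(\delta^{1/6}|\phi|_1)$ in each strip contributes at most $C\delta^{q/6-r}|\phi|_1^q\le C\delta^\tau|\phi|_1^q$ to $V$. We call such errors *negligible*. For $\rho=\delta^\theta$, the quantity $\rho^{-1}\int_Ja\,\phi(\gamma)$ is negligible in either of the cases
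$$|J|=O(\delta),\ \|a\|_{BV}=O(1);\qquad |J|=O(\rho),\ |a|=O(\delta/\rho),\ \operatorname{Lip}a=O(1).\tag{5}$$
In the second case, cut $J$ into intervals of length $\delta$. In both cases (3) gives the bound $C\delta^{5/6-\theta}|\phi|_1$.

It follows from (3) and (5) that
$$\|\psi\phi\|\le C\|\psi\|_{\rm Lip}\|\phi\|.\tag{6}$$

## 4. Long strips are controlled by short strips

The dynamics makes strips longer than the standard length $\delta^\theta$. This section shows that the extra length costs almost nothing.

Let $\mathcal P$ be the space of polynomials in $s$ of degree less than $r$, identified with $\mathbb R^r$ by coefficients. Frequencies are linear functionals $\xi$ on $\mathcal P$. Put $T_jP=P(\cdot+j)$ and $\omega=r(r-1)/2$. The maps $T_j$ preserve volume.

We use the following form of the decoupling theorem of Bourgain, Demeter and Guth.

**Decoupling theorem** [BDG, GLYZ]. Identify the hyperplane $\{\xi(1)=1\}$ with $\mathbb R^{r-1}$ by $(\xi(s),\dots,\xi(s^{r-1}))$. Let $K$ be a power of two. Suppose that $f_j\in L^q(\mathbb R^{r-1})$, $0\le j<K$, has Fourier support in
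$$|\xi((s-j)^i)|\le A,\qquad1\le i<r.\tag{7}$$
Then, for $q\ge r(r-1)$ and every $\epsilon'>0$,
$$\Big\|\sum_jf_j\Big\|_q^q\le C_{A,\epsilon'}K^{q-1-\omega+\epsilon'}\sum_j\|f_j\|_q^q.\tag{8}$$

After rescaling $s$ by $K$, the sets (7) are the standard boxes along the moment curve. Inequality (8) follows from the critical $\ell^2$ estimate by Hölder's inequality and interpolation with $L^\infty$.

**Lemma 2.** Suppose that $g_j\in W^{2,q}(\mathcal P)$ has Fourier support in $\{\frac12\le|\xi(1)|\le2\}$. Then, for every $\epsilon'>0$,
$$\Big\|\sum_{0\le j<N}g_j\circ T_j\Big\|_q^q\le C_{\epsilon'}N^{q-1-\omega+\epsilon'}\sum_j\|g_j\|_{W^{2,q}}^q .$$

*Proof.* We first extend (8), with $N$ in place of $K$, to functions on $\mathcal P$ whose frequencies satisfy (7) and $\frac12\le|\xi(1)|\le2$. This is the iteration of Pramanik and Seeger [PS].

Fix a large integer $m$. By adding zero functions, assume $N=K^m$. Cut the range of $\xi(1)$ smoothly into $O(K^r)$ pieces and dilate each piece. At a cost $CK^{rq}=CN^{rq/m}$, we may then assume $|\xi(1)-1|\le K^{-r}$.

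For $j<K$, replacing $\xi(1)$ by $1$ changes the left side of (7) by at most one. So (8) applies to the first $K$ functions on each slice $\{P(0)=\text{const}\}$, and we integrate over the slices.

The sum of a block of $K^l$ consecutive functions starting at $j_0$ has frequencies with $|\xi((s-j_0)^i)|\le C_AK^{li}$, by the binomial theorem. After an affine change of $s$, the same estimate therefore splits a block of length $K^{l+1}$ into $K$ blocks of length $K^l$. Apply this $m$ times. Since $m$ is arbitrary, the extension follows.

Now write $g_j=\sum_{l\ge0}g_{j,l}$, where $g_{j,l}$ has frequencies $|\xi(s^i)|\le2^{l+1}$ and $\|g_{j,l}\|_q\le C4^{-l}\|g_j\|_{W^{2,q}}$. Group the functions $g_{j,l}\circ T_j$ into blocks of $2^l$ consecutive indices, and rescale $s$ by $2^l$. The block sums satisfy (7) with a fixed $A$. The triangle inequality within blocks costs at most $2^l$ in norm, so the estimates can be summed over $l$. ∎

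**Proposition 3.** If $\rho^r\le\delta\le\delta_0$ and $\delta^\theta\le A\rho$, then
$$V^\circ(\phi;\delta,\rho)\le C_A\,(\rho/\delta^\theta)^\epsilon\,\delta^\tau\|\phi\|^q .$$

*Proof.* Normalize $\|\phi\|=1$ and work in one chart. Multiply $\phi$ by a cutoff in $x$ that equals one on the inner square and vanishes near the top and bottom of the outer square. Extend it by zero to all $x\in\mathbb R$. By (6), its norm remains $O(1)$ when all vertical translates of admissible graphs are allowed. We allow vertical translates in the auxiliary sums $o$ and $W$ below.

Take a Littlewood–Paley decomposition in $x$:
$$\phi=\phi_{\rm top}+\sum_{\eta=2^{-j}\delta_0}\phi_\eta,\qquad \phi_\eta=\phi*_x\eta^{-1}\varphi(\cdot/\eta).$$
Here $\varphi$ is a Schwartz function with $\hat\varphi$ supported in $\{\frac12\le|\xi|\le2\}$. By (3), $|S|_{\phi_{\rm top}}\le C\delta\rho^{-1/6}$, which is negligible.

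*Step 1: graphs of standard length.* Put $\sigma=\eta^\theta$. For an $(\eta,\sigma)$-cell $Q$, let $Q+l$ be its vertical translate by $l\eta$, and set
$$o(Q)=\sum_{l\in\mathbb Z}(1+|l|)^{-2}\sup_{S\in Q+l}|S|_\phi .$$
Young's inequality gives
$$\sigma\sum_Qo(Q)^q\le C\eta^\tau.\tag{9}$$

Let $P$ be an admissible graph in $Q$ over an interval of length $\sigma$, and let $J$ be a subinterval. If $a,\beta$ have bounded $BV$ norms on $J$, then
$$\frac1\sigma\Big|\int_Ja\cdot\big((\eta\partial_x)^i\phi_\eta\big)(P+\eta\beta)\Big|\le C\,o(Q),\qquad i=0,1,2.\tag{10}$$
Indeed, $\varphi^{(i)}$ has integral zero, so the integral in (10) equals
$$\int_{\mathbb R}\int_J\big(\phi(P+\eta y)-\phi(P)\big)\,a(t)\,\varphi^{(i)}(\beta(t)-y)\,dt\,dy .$$
The weight has $BV$ norm $O((1+|y|)^{-4})$. Apply (3), and pass from $P$ to $P+\eta y$ in steps of size at most $\eta$. This proves (10).

We will also use the reproducing formula
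$$\phi_\eta(t,x+\eta\beta)=\int\phi_\eta(t,x+\eta y)\,\tilde\varphi(\beta-y)\,dy,\tag{11}$$
where $\tilde\varphi$ is a Schwartz function whose Fourier transform is one on $[-2,2]$.

*Step 2: graphs of other lengths.* For any $\rho$ with $\rho^r\le\eta$, define
$$W(\eta,\rho)=\rho\sum_{(\eta,\rho)\text{-cells }Q}\ \sup_{\gamma,J}\Big|\frac1\rho\int_J\phi_\eta(\gamma)\Big|^q .$$
The supremum is over strict graphs $\gamma\in Q$ with domain of length $\rho$, and subintervals $J$. We claim that
$$W(\eta,\rho)\le C\eta^\tau\begin{cases}(\sigma/\rho)^q,&\rho\le\sigma,\\(\rho/\sigma)^\epsilon,&\rho\ge\sigma.\end{cases}\tag{12}$$

Suppose $\rho\le\sigma$. The Taylor polynomial $P$ of a strict graph $\gamma$ is admissible over an interval of length $\sigma$, since $\delta_0$ is small. Apply (10) with $\beta=(\gamma-P)/\eta$. Each $(\eta,\sigma)$-cell meets $O(\sigma/\rho)$ of the $(\eta,\rho)$-cells, so (9) gives the claim.

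Suppose $\rho\ge\sigma$. Consider the cells with a fixed index $m$. Their graphs lie over $H=[m\rho,(m+2)\rho]$. Divide $H$ into $N=\lceil2\rho/\sigma\rceil$ intervals $H_j=[t_j,t_j+h]$, so that $\sigma/2\le h\le\sigma$. Identify $\mathbf c\in\mathcal P$ with the polynomial $\eta\,\mathbf c((t-t_0)/h)$. In these coordinates each cell has volume $(2/N)^\omega$.

Let $\mathcal Y\subset\mathcal P$ consist of the polynomials in the cells that contain strict graphs. This set is invariant under vertical translation. Put
$$\Phi(P)=\frac1\rho\sup_{J\subset H}\Big|\int_J\phi_\eta(P)\Big|.$$
By (P), (11) and (3), every polynomial $P$ in the cell of $\gamma$ satisfies
$$\frac1\rho\Big|\int_J\phi_\eta(\gamma)\Big|\le C\int(1+|y|)^{-2}\Phi(P+\eta y)\,dy .$$
Average the $q$-th power over the cell and sum over cells. This gives
$$\sum_Q\sup_{\gamma,J}\Big|\frac1\rho\int_J\phi_\eta(\gamma)\Big|^q\le CN^\omega\int_{\mathcal Y}\Phi^q\,d\mathbf c.\tag{13}$$

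Define
$$g_j(\mathbf c)=\int_0^1\phi_\eta(t_j+hs,\eta\,\mathbf c(s))\,ds .$$
Let $g_j^*$ be the supremum of the absolute value of this integral over subintervals of $[0,1]$. Then
$$\Phi\le\frac CN\max_{j_1\le j_2}\Big|\sum_{j=j_1}^{j_2}g_j\circ T_j\Big|+\frac CN\max_jg_j^*\circ T_j.\tag{14}$$

We next localize these functions. Let
$$Z=\Big\{\mathbf c:\ |c_i|\le\frac{1+b}2\cdot\frac{R_ih^i}{i!\,\eta}\ \text{ for }1\le i<r\Big\}.$$
A polynomial in $\mathcal Y$ is within $O(\eta)$ on $H$ of the Taylor polynomial of a strict graph. Hence every $T_j\mathcal Y$ lies within a bounded distance of $Z$.

Choose a cutoff $\chi(c_1,\dots,c_{r-1})$ with uniformly bounded derivatives that equals one on every $T_j\mathcal Y$ and is supported within a bounded distance of $Z$. On $\mathcal Y$ we may replace $g_j,g_j^*$ in (14) by $\chi g_j,\chi g_j^*$. Since $\chi$ is independent of $c_0$, the function $\chi g_j$ has frequencies $\frac12\le|\xi(1)|\le2$.

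For $\mathbf c\in Z$, the graph $\eta\,\mathbf c((t-t_j)/h)$ is admissible on $[t_j,t_j+\sigma]$. Each point of $\operatorname{supp}\chi$ differs from a point of $Z$ by a bounded polynomial, which we use as $\beta$ in (10). The $(\eta,\sigma)$-cells have bounded diameter in these coordinates. Thus
$$\|\chi g_j\|_{W^{2,q}}^q+\|\chi g_j^*\|_q^q\le C\sum_{Q\text{ over }t_j}o(Q)^q .$$

Every partial sum in (14) is a sum of $O(\log 2N)$ dyadic blocks, and each index lies in $O(\log 2N)$ such blocks. Apply Lemma 2 to each block with $\epsilon'=\epsilon/2$. The right side of (13) is at most
$$CN^{\omega-q}\big(N^{q-1-\omega+\epsilon}+1\big)\sum_j\sum_{Q\text{ over }t_j}o(Q)^q\le CN^{\epsilon-1}\sum_j\sum_{Q\text{ over }t_j}o(Q)^q .$$
Multiply by $\rho\asymp N\sigma$ and sum over $m$. Each $(\eta,\sigma)$-cell is counted $O(1)$ times, so (9) gives (12).

*Step 3: summing over frequencies.* Return to the $\delta,\rho$ of the proposition. There are three ranges of $\eta$.

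If $\rho^r\le\eta\le\delta$, estimate the two graphs of a strip separately. Each $(\eta,\rho)$-cell meets $O(1)$ of the $(\delta,\rho)$-cells. By (P) and (12),
$$V^\circ(\phi_\eta;\delta,\rho)\le C_A(\rho/\eta^\theta)^\epsilon\eta^\tau.\tag{15}$$

If $\eta<\rho^r$, choose one strip in each $(\delta,\rho)$-cell. Cut its graphs into equal pieces with domains of length $\rho_1\in[\eta^{1/r}/2,\eta^{1/r}]$. The $(\eta,\rho_1)$-cell of a piece determines its position up to $\rho_1$, and its $i$-th derivative up to $O(\rho_1^{r-i})=O(\delta\rho^{-i})$. Each such cell therefore receives $O(1)$ pieces. Hölder's inequality gives $V^\circ(\phi_\eta;\delta,\rho)\le CW(\eta,\rho_1)$, so (15) holds again.

If $\eta>\delta$, apply (11) with $\beta=(\bar\gamma-\gamma)/\eta$ and with $\beta=0$, and subtract. By (P), $\|\beta\|_{BV}\le C\delta/\eta$, so we gain a factor $\delta/\eta$ in each strip. Each $(\eta,\rho)$-cell meets $O((\eta/\delta)^r)$ of the $(\delta,\rho)$-cells. Thus
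$$V^\circ(\phi_\eta;\delta,\rho)\le C(\delta/\eta)^{q-r}W(\eta,\rho)\le C_A(\delta/\eta)^{(1-\theta)q-r-\tau}(\rho/\delta^\theta)^\epsilon\delta^\tau .$$

Since $\tau>\theta\epsilon$ and $(1-\theta)q>r+\tau$, the $q$-th roots of these bounds form convergent geometric series on both sides of $\eta=\delta$. ∎

## 5. The effect of the dynamics

For an operator $L$ that is bounded for $|\cdot|_1$, let $\operatorname{ess}(L)$ be the infimum of the $\Gamma$ for which
$$[L\phi]\le\Gamma[\phi]+C|\phi|_1$$
holds with some $C$. This quantity is subadditive and submultiplicative.

**Proposition 4.** Let $L\phi=w\cdot\phi\circ F^n$, where $w$ is Lipschitz and $0\le w\le1$. The following hold with $C$ independent of $n$ and $w$.

(a) If $n=1$ and $\lambda_c\le\zeta$ on $\operatorname{supp}w$, where $\zeta>0$, then $\operatorname{ess}(L)^q\le C\zeta^{\tau-\theta\epsilon}$.

(b) If $\operatorname{supp}w$ contains no critical point of $F^n$, then $\operatorname{ess}(L)^q\le C\Theta_n\Lambda^{3\epsilon n}$.

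*Proof.* We estimate $V(L\phi;\delta,\rho)$ for $\rho=\delta^\theta$. Scales bounded away from zero are controlled by $|\phi|_1$, so we may take $\delta$ small in terms of $n$, $w$ and $\zeta$. Constants without subscripts are independent of these data.

Choose one strip $S=(\gamma,\bar\gamma)$ in each cell that contains a strip.

*Step 1: the image of a strip.* The images of $\gamma$ and $\bar\gamma$ under $F^n$ are strict graphs in one chart. Their domains agree up to end intervals of length $O_n(\delta)$.

Change variables to these domains. The integrals of $L\phi$ become integrals of $\phi$ with weights $a$ and $\bar a$, each given by $w/|u_n|$ along its graph. These weights have Lipschitz constant $O_{n,w}(1)$, and (P) gives $|a-\bar a|=O_{n,w}(\delta/\rho)$. By (5), up to a negligible error we may use a common interval and the single weight $a$.

Discard the strips with $w=0$ on $\gamma$. Choose a dyadic number $X\asymp|u_n|$ such that the common domain has length between $X\rho$ and $2X\rho$. For small $\delta$ we have $\|a\|_{BV}\le C/X$.

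Put $v_*=\max_\gamma|v_n|$. By Taylor's formula, the vertical distance between the two images is at most $v_*\delta+O_n(\delta^2)$. Fix a large constant $A_n$, and let $Y$ be the least dyadic number with
$$Y\ge2\max(v_*,A_n\delta).$$
The images are then $Y\delta$-close. Cover their common domain by two intervals of length $X\rho$ and use (3). One of the two gives a strict $(Y\delta,X\rho)$-strip $S'$ with
$$|S|_{L\phi}\le C|S'|_\phi+\text{negligible error}.$$

Proposition 3 applies at this scale. Indeed, $(X\rho)^r=X^r\delta^2\le Y\delta$ for large $A_n$, and $Y^\theta\le CX$ by (2) and partial hyperbolicity.

Let $\mathfrak m(X,Y)$ be the largest number of chosen strips of type $(X,Y)$ whose strips $S'$ lie in one cell. Apart from negligible errors, the contribution of this type to $V(L\phi;\delta,\rho)$ is at most
$$C\,\mathfrak m(X,Y)\,X^{\epsilon-1}Y^{\tau-\theta\epsilon}\,\delta^\tau\|\phi\|^q.\tag{16}$$

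*Step 2: counting strips with $v_*\ge A_n\delta$.* Fix a target cell and a polynomial $P$ in it. We may also fix the source chart. By (P), the image of every graph $\gamma$ being counted is $CY\delta$-close to $P$.

Along $\gamma$, the function $v_n$ is within $O_n(\rho^{r-1})=O_n(\delta)$ of a polynomial of degree less than $r$. For large $A_n$, Markov's inequality for polynomials gives a subinterval of length $\asymp\rho$ on which $|v_n|\ge v_*/4\asymp Y$. We take it at distance $\asymp\rho$ from the endpoints. Its image contains one of $O(1)$ fixed intervals $J^*$ of length $\asymp X\rho$. Fix $J^*$ as well.

Near $\gamma$, use the coordinates $s=(F^n)_1(t,x)$ and $y=x-\gamma(t)$. In these coordinates,
$$\partial_y(F^n)_2=v_n+O_n(|y|).$$
For large $A_n$, there is therefore a continuous path $z_\gamma(s)$ of regular points, with $|y|\le C\delta$, such that
$$F^n(z_\gamma(s))=(s,P(s)),\qquad s\in J^* .$$

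Two such lifts that agree at one $s$ agree everywhere, by local injectivity. Graphs with the same lift are $C\delta$-close on a fixed interval of length $\asymp\rho$, so by (P) they occupy $O(1)$ cells. Fix $s_0\in J^*$. The number of strips is then at most $C$ times the number of distinct points $z_\gamma(s_0)$.

In case (a), there are at most $D$ such points.

In case (b), we claim that there are at most $C\Theta_nXY^{-\tau_0}$ of them once $\delta$ is small. Only finitely many types $(X,Y)$ occur, so we may fix the type and let $\delta\to0$. The $k$-jets of the image graphs at $s_0$ differ by
$$O_{n,w}(\delta\rho^{-k})=O_{n,w}(\delta^{1-k\theta})\longrightarrow0 .$$
Distinct preimages of one point near $\operatorname{supp}w$ are uniformly separated. Along a subsequence, the distinct lifts thus give distinct jets in $\mathcal A$ with a common image under $\hat F^n$. By (2), each has weight at least $Y^{\tau_0}/(CX)$. The definition of $\Theta_n$ proves the claim.

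*Step 3: counting strips with $v_*<A_n\delta$.* For small $\delta$ these occur only in case (a). Along such a graph, $\det DF=O(\delta)$ over an interval of length $\rho\gg\delta$. As $\delta\to0$, these graphs can therefore accumulate only at critical points where the critical curve has slope at most $bR_1$ in absolute value.

By (N), this compact set is covered by finitely many boxes in which $\partial_x\det DF$ is bounded away from zero and the critical set is a graph $\Gamma$. We may also assume that the derivative of $t\mapsto F_1(t,\Gamma(t))$ is bounded away from zero.

In such a box, $|\gamma-\Gamma|\le C\delta$, and the target cell determines the domain of $\gamma$ up to $O(\rho)$. By (P), only $O(1)$ of these strips go to any one target cell.

*Step 4: summation.* In case (a), we have $X\asymp1$, $Y\le C\zeta$ and $\mathfrak m(X,Y)\le C$. Summing (16) over dyadic $Y$ proves (a).

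In case (b), expression (16) is at most $C\Theta_nX^\epsilon Y^{(2-\theta)\epsilon}\delta^\tau\|\phi\|^q$. Summing over dyadic $X,Y\le C\Lambda^n$ proves (b). ∎

**Corollary 5.** $U$ is bounded for $\|\cdot\|$, and $\operatorname{ess}(U^n)\to0$.

*Proof.* Boundedness follows from (a) with $w=1$ and from (4).

Choose $w$ equal to one near the critical set and supported in $\{\lambda_c\le\zeta\}$. Put $U_0=wU$ and $U_1=(1-w)U$. Then
$$U^n=U_1^n+\sum_{i<n}U_1^iU_0U^{n-1-i}.$$
Apply (b) to $U_1^n$ and (a) to each factor in the sum:
$$\operatorname{ess}(U^n)\le(C\Theta_n\Lambda^{3\epsilon n})^{1/q}+nC^n\zeta^{(\tau-\theta\epsilon)/q}.$$
Let $\zeta\to0$, and then $n\to\infty$. ∎

## 6. Proof of Theorem D

### Quasi-compactness

Let $\mathcal B$ be the completion of the complex Lipschitz functions for $\|\cdot\|$, modulo functions of norm zero. Since $\|\cdot\|$ is a supremum of $|\cdot|_0$-continuous seminorms, $|\cdot|_0$ is a norm on $\mathcal B$.

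Suppose that $\gamma,\bar\gamma$ are admissible and $\delta$-close over $I$. Cut $I$ into intervals of length $\delta^\theta$ and a remainder. Hölder's inequality gives
$$\Big|\int_I\big(\phi(\gamma)-\phi(\bar\gamma)\big)\Big|\le C(\delta^{\tau/q}+\delta^{5\theta/6})\|\phi\|.\tag{17}$$
Dependence on the endpoints of $I$ is controlled by $|\phi|_1$. By Arzelà–Ascoli, the unit ball of $\mathcal B$ is totally bounded for $|\cdot|_0$.

By Corollary 5 and (4), for large $n$ and then large $K$, the equivalent norm $\|\phi\|'=[\phi]+K|\phi|_1$ satisfies
$$\|U^n\phi\|'\le\tfrac12\|\phi\|'+C|\phi|_0 .$$
Together with (4), this shows that $U$ is power bounded. Hennion's theorem [H] says that such an inequality, with total boundedness of the unit ball, makes the essential spectral radius less than one.

Hence $\mathcal B$ splits into two invariant subspaces. On the first, which is finite-dimensional, $U$ is diagonalizable with eigenvalues of modulus one. On the second, $U^n$ decays exponentially. Let $\Pi$ be the projection onto the first. Then $\Pi=\lim U^{n_j}$ along some sequence $n_j\to\infty$.

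### The measures

Let $\ell$ denote the normalized measure $dt/|I|$ on an admissible graph. These functionals separate the points of $\mathcal B$. So the functionals $\ell\circ\Pi=\lim F_*^{n_j}\ell$ span
$$\mathcal M=\{\nu\in\mathcal B^*:\nu\circ\Pi=\nu\}.$$
In particular, $\mathcal M$ is spanned by finitely many probability measures.

For each such measure $\nu$, its component with eigenvalue $\zeta$ is the Cesàro limit $\nu_\zeta$ of $\zeta^{-n}F_*^n\nu$. Thus $|\nu_\zeta|\le\nu_1$. Averaging the measures $\nu_1$ gives an invariant probability $\mu\in\mathcal M$ such that every element of $\mathcal M$ has the form $h\mu$ with $h$ bounded.

Composition with $F$ is an isometry of $L^2(\mu)$. For $|\zeta|=1$, the equation $F_*(h\mu)=\zeta h\mu$ is therefore equivalent to $h=\zeta\,h\circ F$.

Conversely, let $h$ be any bounded solution of this equation. For Lipschitz $\psi$ we have $\psi\mu\in\mathcal B^*$, by (6). The Cesàro limit of $\zeta^{-n}F_*^n(\psi\mu)$ lies in $\mathcal M$, and its total variation distance from $h\mu$ is at most $\|\psi-h\|_{L^1(\mu)}$. As $\mathcal M$ is finite-dimensional, $h\mu\in\mathcal M$.

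So $\{h:h\mu\in\mathcal M\}$ is the span of all bounded eigenfunctions. It is a finite-dimensional unital algebra closed under conjugation. It is therefore spanned by the indicators of a finite partition, which composition with $F$ permutes.

Let $\mu_1,\dots,\mu_N$ be the normalized restrictions of $\mu$ to the atoms, and let $p$ be the order of the permutation. For suitable nonzero $e_i\in\mathcal B$,
$$\|U^{pn}-\Pi\|\le Ce^{-cn},\qquad \Pi f=\sum_i\mu_i(f)e_i.\tag{18}$$
The measure $\lim F_*^{pn}(\psi\mu_i)$ lies in $\mathcal M$, is dominated by a multiple of $\mu_i$, and has mass $\mu_i(\psi)$. Hence
$$\mu_i(\psi\,\Pi f)=\mu_i(\psi)\mu_i(f)\qquad(f\in\mathcal B,\ \psi\text{ Lipschitz}).\tag{19}$$
Equations (6), (18) and (19) give exponential mixing of $(F^p,\mu_i)$ for Lipschitz observables.

### The basins

Fix $\ell$ and a real Lipschitz function $\phi$. By (6) and (18),
$$\ell\big(\phi\circ F^{pn}\cdot\phi\circ F^{p(n+m)}\big)=\text{const}+O(e^{-cn}+e^{-cm}).$$
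The Birkhoff averages $A_n$ of $\phi$ under $F^p$ thus satisfy $\|A_n-A_{n'}\|_{L^2(\ell)}^2=O(1/n)$ for $n'\ge n$. They converge almost everywhere along the squares, and then along all integers by boundedness. It follows that the empirical measures of $\ell$-almost every point $z$ converge to some measure $\nu_z$.

Expand a product of Birkhoff averages. Tuples of times with a bounded gap have vanishing proportion, so (18) and (19) give
$$\int\prod_{j=1}^m\nu_z(\phi_j)\,d\ell(z)=\sum_i\ell(e_i)\prod_{j=1}^m\mu_i(\phi_j).$$
By Stone–Weierstrass, the law of $\nu_z$ is $\sum_i\ell(e_i)\delta_{\mu_i}$. Therefore
$$\ell(B_i)=\ell(e_i),\qquad \ell\Big(\bigcup_iB_i\Big)=1.\tag{20}$$
Since $e_i\ne0$, some graph has $\ell(B_i)>0$. By (17) and Fubini's theorem, $B_i$ has positive area.

Locally, $M$ is fibred by smooth arcs transverse to $E^c$ and to $\partial M$. By domination and (1), a fixed iterate $F^{pn_1}$ maps these arcs to finite unions of admissible graphs. So (20) shows that the basins cover almost all of $M$. It also follows that
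$$\Big|\int\psi\cdot\phi\circ F^{pn_1}\,d\mathrm{Leb}\Big|\le C\|\psi\|_{\rm Lip}|\phi|_0 .$$
By (18), the integrals $\int\psi\cdot\phi\circ F^{pn}\,d\mathrm{Leb}$ converge exponentially. Cesàro averaging identifies the limit as $\sum_i\mu_i(\phi)\int_{B_i}\psi\,d\mathrm{Leb}$.

Both estimates extend to Hölder observables by mollifying at an exponentially small scale. This proves Theorem D. ∎

## 7. Proof of Theorem A

By Theorem D, it suffices to approximate a smooth $F$ satisfying (N) by maps satisfying (T$_k$) for some $k$. We use perturbations that are small in low derivatives and large in very high derivatives.

Choose $\kappa>1$ with $\min\lambda_u>\kappa^5$. Choose the charts so accurately that $|u|$ is within a factor $\kappa^{1/2}$ of $\lambda_u$, and that changes of chart alter the horizontal length of admissible tangent vectors by at most a factor $\kappa$. Let $\mathcal U$ be a small $C^\infty$ neighbourhood of $F$.

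**Reduction to separating two discs.** Suppose that $G\in\mathcal U$ identifies two distinct points at distance at most $\eta$. Then $\lambda_c\le C\eta$ at both, by Taylor's formula. Fix $\eta$ with $CD\eta<1$. Any subset of a fibre $G^{-1}(z)$ of diameter at most $\eta$ then satisfies $\sum\lambda_c/\lambda_u<1$. For a single point this is just domination.

So (T$_k$) holds with $n_0=\tau_0=1$, provided that unstable $k$-jets based at distance at least $\eta$ always have different images.

Cover the compact set of pairs of points at distance at least $\eta$ by finitely many products $K\times K'$ of small disjoint closed discs. Say that $G$ *separates* $K,K'$ if, for some $k$,
$$\hat G(\mathcal J_k(G)|_K)\cap\hat G(\mathcal J_k(G)|_{K'})=\emptyset .$$
This property persists when $k$ increases. It is open in $G$, because $\mathcal J_k(G)$ is upper semicontinuous. It therefore suffices to prove that it is dense in $\mathcal U$ for each pair.

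Take the discs small and then shrink $\mathcal U$. There is nothing to prove if one disc misses $F(M)$ or if their images are disjoint. Otherwise each disc lies in a chart, and both images lie in one chart. After exchanging the discs if necessary, there is a number $\bar\lambda$ such that
$$|u|\le\kappa\bar\lambda\ \text{ on }K,\qquad |u|\ge\bar\lambda/\kappa\ \text{ on }K' .$$

**The perturbation.** Given $G\in\mathcal U$, define in these charts
$$G_\Omega=G+\big(0,\ \Omega^{-m}\chi(t,x)\cos\Omega t\big).$$
Here $\chi=1$ near $K$, and $\chi$ is supported in a small neighbourhood of $K$ disjoint from $K'$. Fix $m\ge4$ so large that $G_\Omega\in\mathcal U$ for all large $\Omega$, and that $G_\Omega$ is as close to $G$ as we wish.

Let $Y_i(\Omega)$ be the supremum of $|\gamma^{(i)}|$ over all unstable jets of $G_\Omega$, in all charts. Every unstable jet is the image of another. Using (1), the bound $|v|/|u|^i\le b^{-2}$, and induction on $i$, we obtain
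$$Y_i(\Omega)=O_i(1+\Omega^{i-m}).$$
For $i>m$, the term $E_i$ in (1) is $o(\Omega^{i-m})$. Indeed, each of its factors has order less than $i$, and $l\ge2$ factors of order greater than $m$ have total exponent at most $i-m-(l-1)(m-1)$.

In any pair of charts, the term in (1) containing $D^iG_\Omega$, before division by $u^i$, is at most $(C\kappa^i+o(1))\Omega^{i-m}$. Here $C$ is independent of $i$, because the leading contribution has all $i$ derivatives on the cosine. Since $|u|\ge\kappa^4$, the numbers $y_i=\limsup_{\Omega\to\infty}\Omega^{m-i}Y_i(\Omega)$ satisfy $y_i\le b^{-2}y_i+C\kappa^{-3i}$. Thus
$$y_i\le C\kappa^{-3i}\qquad(i>m).$$

For the image of an unstable jet based in $K'$, formula (1) gives
$$\Omega^{m-i}|\tilde\gamma^{(i)}|\le(\kappa\bar\lambda)^{-i}\,C\kappa^{-i}+o(1).$$
For a jet based in $K$, the bracket in (1) also contains $\Omega^{i-m}\cos(\Omega t+i\pi/2)$. For at least one $i\in\{k-1,k\}$, this cosine has modulus at least $1/2$. For that $i$, and for large $k$,
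$$\Omega^{m-i}|\tilde\gamma^{(i)}|\ge(\kappa\bar\lambda)^{-i}\big(\tfrac12-C\kappa^{-3i}\big)-o(1).$$
Choose $k$ large and then $\Omega$ large. The two bounds are incompatible, so $G_\Omega$ separates $K,K'$.

For skew products, use the product coordinates as charts. The perturbation then changes only $f$. This proves both assertions of Theorem A. ∎

## 8. Proofs of Theorems B and C

### Viana maps

Here $\lambda_u=d$ and $\lambda_c=2|x|<4$. All critical points are folds, so (N) holds. We verify (T$_1$) with $n_0=1$.

A slope $s$ at $(t,x)$ is sent to
$$s'=(2\pi\alpha\cos2\pi t-2xs)/d .$$
Unstable slopes therefore satisfy $|s|\le2\pi|\alpha|/(d-4)$. For the unstable preimages of a given 1-jet, the values $\cos2\pi t$ lie in an interval of length $8/(d-4)\le2/3$. The possible angles $2\pi t\in[-\pi,\pi)$ form a grid of spacing $2\pi/d$.

Suppose that at least $d/2$ of these angles occur. Let $\theta_1$ and $\theta_2$ be the least and greatest of their absolute values. Counting grid points in arcs centred at $0$ and at $\pi$, and then points of one sign, gives
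$$\theta_2\ge\frac\pi2-\frac\pi d\ge\frac{7\pi}{16},\qquad\theta_1\le\frac{9\pi}{16},\qquad\theta_2-\theta_1\ge\frac\pi2-\frac{2\pi}d\ge\frac{3\pi}8 .$$
So $[\theta_1,\theta_2]$ contains an interval of length $3\pi/8$ with midpoint in $[\pi/4,3\pi/4]$. On that interval the cosine varies by at least $\sqrt2\sin(3\pi/16)>0.78$. This is a contradiction.

Thus fewer than $d/2$ values of $t$ occur, and each gives at most two values of $x$. The sum in (T$_1$) is at most $4^{\tau_0}(d-1)/d$, which is less than one for small $\tau_0$. Theorem D gives (EM) on a $C^3$ neighbourhood.

Finally, a mixing absolutely continuous invariant probability is ergodic for $F^p$ and gives full mass to $\bigcup B_i$. It is therefore one of the $\mu_i$. Applying (EM) to $\phi\circ F^j$ for $0\le j<p$ gives exponential decay at all times. This proves Theorem B. ∎

### Additive forcing

Let $L=\max|T'|$ and take $d\gg L$. Condition (N) holds, and unstable slopes are $O(1/d)$. The unstable preimages of a jet with slope $s'$ satisfy $|h'(t)-ds'|\le C/d$. The number of such $t$ in a grid of spacing $1/d$ is at most
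$$d\,\sup_y\mathrm{Leb}\{|h'-y|\le C'/d\}=o(d),$$
because $h'_*\mathrm{Leb}$ has no atoms. The map $T$ has boundedly many preimages of each point. So (T$_1$) holds for large $d$, and $F$ has (EM).

It remains to show that $N=1$. Call a graph *pure of type $i$* if almost all its points lie in $B_i$. Images of pure graphs are pure, with the types permuted.

Pure graphs of each type exist. Indeed, iterate small arcs around a density point of $B_i$ on an admissible graph. Bounded distortion gives graphs of a fixed length with $\ell(B_i)\to1$. By (17) and (20), any limit graph is pure.

Pure graphs of different types cannot cross. Near a crossing, suitable arcs would have images under $F^{pn}$ of fixed length and at distance $O((L/d)^{pn})$. This contradicts (17) and (20).

By iterating, we obtain pure graphs of every type over arbitrarily long intervals of the lifted variable $t$, with slope $O(1/d)$. Apply $F$ once more and use that $h$ is onto. For every type and every $x\in\mathbb T$, we obtain a pure graph over $[-1,2]$ within $O(1/d)$ of height $x$.

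Since $T$ is nonconstant and $h'$ is nowhere locally constant, we can choose $x_0,x_1$ and $t_0,t_1\in[0,1]$, independently of $d$, with
$$T(x_0)+h(t_0)=T(x_1)+h(t_1),\qquad h'(t_0)\ne h'(t_1).$$
Suppose $N\ge2$, and take pure graphs $\gamma_0,\gamma_1$ of different types near the heights $x_0,x_1$. Choose $j/d$ within $1/d$ of $t_1-t_0$. The points $F(t,\gamma_0(t))$ and $F(t+j/d,\gamma_1(t+j/d))$ have the same first coordinate. Their heights differ by
$$T(x_0)+h(t)-T(x_1)-h(t+t_1-t_0)+O(1/d).$$
For large $d$, this changes sign near $t_0$. Two pure graphs of different types then cross, which is impossible.

Hence $N=1$, and so $p=1$. This proves Theorem C. ∎

Horizontal segments are admissible, so (18) applies uniformly on horizontal circles. The convergence in Theorem C therefore also holds for Lipschitz $\phi$ and $\psi=\psi(x)\in L^1$. This is the estimate of [GMT] with the additive error equal to zero.
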